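\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathfrak X}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pair}[2]{\langle#1,#2\rangle}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\ff}{\mathbf f}
\newcommand{\bh}{\mathbf h}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}

\title{\sc When is $\B(E)$ amenable for a Banach lattice $E$?}
\author{Claude}
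\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Choi proved that $\B(L_1)$ is not approximately amenable. We obtain the same conclusion for every non-reflexive Banach lattice, and for every Banach lattice that has a complemented subspace with a symmetric basis.

We then show that the result does not extend to all infinite-dimensional Banach lattices. There is a uniformly convex space $\X$ with an unconditional basis such that every operator on $\X$ is diagonal plus compact and $\B(\X)$ is amenable. This answers Runde's question of whether $\B(E)$ can be amenable for an infinite-dimensional reflexive space $E$.

\bigskip\noindent
Keywords: amenable Banach algebras, Banach lattices, Calder\'on products, spaces with few operators.

\bigskip\noindent
MSC 2020: 47L10, 46B42 (primary); 46B03, 46B70, 46H20 (secondary)
\end{abstract}

\section{Introduction}

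All spaces and algebras in this paper are complex, and all bases are infinite.

B. E. Johnson asked in \cite{Joh} whether $\B(E)$ can be amenable when $E$ is infinite-dimensional. It can, as the Argyros--Haydon space shows \cite{AH}, but that space is neither reflexive nor a lattice. For the classical spaces the answers have been negative. The Hilbertian case comes from ${\rm C}^*$-algebra theory, and $\ell_1$ was settled by C. J. Read \cite{Read}. After a simplification by G. Pisier \cite{Pis}, N. Ozawa \cite{Oza} treated $\ell_1$, $\ell_2$ and $\ell_\infty$ together, by an argument which also excludes approximate amenability. V. Runde \cite{Run} proved that $\B(\ell_p)$ and $\B(L_p)$ are not amenable for $1<p<\infty$. (Wider criteria were proposed in the preprint \cite{DN}, but they depend on an incorrect hereditary principle; see Remark~\ref{r:DN}.)

Our starting point is the theorem of Y. Choi \cite{Choi} that no closed subalgebra of $\B(L_1)$ containing the representable operators is approximately amenable. Non-amenability of $\B(L_1)$ itself had also been obtained through the thesis of E. Aldabbas, as explained in \cite{Choi}. Choi suggested other Banach lattices as the next case to study. Our first result shows that his theorem needs nothing about the lattice $L_1$ beyond its failure to be reflexive.

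\begin{thm}\label{t:A}
Let $E$ be a Banach lattice which is not reflexive, or which has a complemented subspace with a symmetric basis. Then there is a set of at most three operators on $E$ which is contained in no approximately amenable closed subalgebra of $\B(E)$. In particular, $\B(E)$ is not approximately amenable.
\end{thm}

One would like to remove the hypotheses and cover every infinite-dimensional Banach lattice. Our second result shows that this is impossible, even for amenability.

\begin{thm}\label{t:B}
There is a uniformly convex Banach space $\X$ with a $1$-unconditional basis such that
\begin{itemize}
\item[\rm(i)] every operator on $\X$ is the sum of a diagonal operator and a compact operator;
\item[\rm(ii)] $\B(\X)$ is amenable.
\end{itemize}
\end{thm}

Part (ii) answers \cite[Question 2]{RunS}, which asks for a reflexive example. The closest result to (i) that we know is due to W. T. Gowers and B. Maurey \cite[\S5.1]{GM2}: every operator on the space of \cite{Gow} is diagonal plus \emph{strictly singular}. For (ii) we need the remainder to be compact.

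The proof of Theorem~\ref{t:A} has two cases. One extends Ozawa's method to arbitrary lattices. The other, in the spirit of \cite{Choi}, exploits a left--right asymmetry of a single operator. Theorem~\ref{t:B} uses the almost disjoint sets by which E. Odell and Th. Schlumprecht distorted $\ell_2$ \cite{OS}, and the coding of Maurey and Rosenthal \cite{MR}, in the manner of \cite{GM1,Gow}. Our departure from the usual constructions is that the coding is never iterated. We use it to make a sequence of explicit renormings of one space, and then take their infinite Calder\'on product. Interpolation of a family of norms was used earlier in this subject by V. Ferenczi \cite{Fer}.

\section{Background and preliminaries}

\subsection{Notation and other conventions}

We write $\B(E)$ and $\K(E)$ for the bounded and the compact operators on $E$. Standard facts about Banach spaces and lattices can be found in \cite{Die,LT,MN}.

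A \emph{lattice norm} on $c_{00}$ or $\C^M$ is a norm for which the unit vectors $e_n$ have norm one and $|x|\le|y|$ implies $\norm x\le\norm y$. Its dual norm, for the pairing $\pair fx=\sum_n f(n)x(n)$, is marked with a star. Products and powers of vectors are coordinatewise, and $P_Ax=1_Ax$. For finite non-empty sets, $A<A'$ means $\max A<\min A'$. Such relations are applied to vectors through their supports. Given a sequence $(w_k)$ and a finite non-empty set $F$, put
\[ w[F]=|F|^{-1/2}\sum_{k\in F}w_k . \]

\subsection{Amenable Banach algebras}

Tensors always carry the projective norm. We put $T\cdot(a\otimes b)=Ta\otimes b$, $(a\otimes b)\cdot T=a\otimes bT$ and $\pi(a\otimes b)=ab$. A net $(d_\alpha)$ in $A\widehat\otimes A$ is an \emph{approximate diagonal} for $A$ if $T\cdot d_\alpha-d_\alpha\cdot T\to0$ and $T\pi(d_\alpha)\to T$ for each $T\in A$. The algebra is \emph{amenable} if it has a bounded approximate diagonal. It is \emph{approximately amenable} if its unitization $A^\#$ has an approximate diagonal (see \cite[Theorem 2.1]{GLZ}). Commutative ${\rm C}^*$-algebras are amenable, and amenability passes to quotients and extensions \cite{Joh}.

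Call a finite set $\mathcal S\subseteq\B(E)$ an \emph{obstruction} if
\[ \inf\Big\{\sum_{S\in\mathcal S}\norm{S\cdot d-d\cdot S}\ :\ d\in\B(E)\otimes\B(E),\ \pi(d)=I\Big\}>0, \]
where $\otimes$ is the algebraic tensor product.

\begin{lem}\label{l:obs}
A closed subalgebra $A\subseteq\B(E)$ which contains an obstruction is not approximately amenable.
\end{lem}

\begin{proof}
Otherwise, push an approximate diagonal through the unital homomorphism $A^\#\to\B(E)$, approximate its terms by algebraic tensors $d$, and add $(I-\pi(d))\otimes I$ to each. This shows that the infimum is zero.
\end{proof}

\subsection{Preliminary results}

The first lemma is proved in the second half of \cite[\S5]{Oza}. Two of its matrices come from generators of ${\rm SL}_3(\mathbb Z)$ acting on the projective plane over $\mathbb F_p$, and the third is diagonal. We write $\norm\cdot_{S_1}$ for the trace norm.

\begin{lem}[Ozawa]\label{l:oza}
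There are $\kappa>0$ and, for each prime $p$, signed permutation matrices $h_{p,1},h_{p,2},h_{p,3}$ of size $n=p^2+p+1$, such that
\[ \sum_{i=1}^3\norm{h_{p,i}X-Xh_{p,i}}_{S_1}\ge\kappa\norm X_{S_1} \]
for every $n\times n$ matrix $X$ of rank at most $n/2$.
\end{lem}

Next we need the finite-dimensional form of Lozanovskii's factorization \cite{Loz}.

\begin{lem}\label{l:loz}
Fix a lattice norm on $c_{00}$ and a probability vector $u\in c_{00}$. The quantity
\[ \Ent(u)=\max\Big\{\sum\nolimits_{n\in\supp u}u(n)\log w(n): w\ge0,\ \norm w\le1\Big\} \]
is attained at some $w$ with $\supp w=\supp u$, and then $\norm{u/w}^*\le1$ (with $0/0=0$).
\end{lem}

\begin{proof}
A maximizer exists by compactness. Differentiating along the segment from $w$ to any $v\ge0$ in the unit ball gives $\pair{u/w}{v}\le1$.
\end{proof}

The last lemma is a version of the construction in \cite{OS}. We need more freedom in choosing the averages than the usual statement provides, so we prove it in Appendix~\ref{app}. Put $\eps_t=5\cdot2^{-t/2}$.

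\begin{lem}[after Odell--Schlumprecht]\label{l:OS}
There are positive integers $n_t$, $L_r$ and sets $B_t\subseteq\{w\in c_{00}:w\ge0,\ \norm w_2\le1\}$, for $t,r\in\N$, with the following properties.
\begin{itemize}
\item[\rm(a)] If $0\le v\le w\in B_t$ then $v\in B_t$. If $v\in B_s$, $w\in B_t$ and $s<t$, then $\pair vw\le\eps_s$.
\item[\rm(b)] Let $w_1<w_2<\cdots$ be non-negative unit vectors of $\ell_2$, and let $H_1<H_2<\cdots$ be sets with $|H_r|=L_r$. Then there are non-empty sets $F_r\subseteq H_r$ such that the vectors $w'_r=w[F_r]$ satisfy the following: for each $t$ there is an infinite $R\subseteq\N$ with $w'[F]\in B_t$ whenever $F\subseteq R$ and $|F|=n_t$.
\end{itemize}
\end{lem}

\section{The key operators on a Banach lattice}

In this section $E$ is a Banach lattice. Finitely many vectors of $E$ lie in a principal ideal, which is a $C(K)$-space by Kakutani's theorem. Finitely many functionals restrict to measures on $K$, and these have densities with respect to a single finite measure $\mu$. So any finite-dimensional spaces of vectors $x$ and functionals $\phi$ may be regarded as spaces of functions, with
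\begin{equation}\label{e:rep}
\phi(x)=\int\phi x\,d\mu,\qquad \int|\phi||x|\,d\mu=\pair{|\phi|}{|x|}=\sup_{|z|\le|x|}|\phi(z)|\le\norm\phi\norm x.
\end{equation}
This local representation is enough for estimating tensors. Indeed, finitely many elements of $\B(E)\otimes\B(E)$ always lie in $\mathcal A\otimes\mathcal A$ for some finite-dimensional subspace $\mathcal A\subseteq\B(E)$ in which their projective norms are at most doubled. We call such an $\mathcal A$ \emph{adequate} for them.

\begin{prop}\label{p:sym}
If $E$ has a complemented subspace with a symmetric basis, then there is an obstruction consisting of three operators which factor through that subspace.
\end{prop}

\begin{proof}
Let $(e_k)$ be the basis, and let $e_k^*\in E^*$ be the coordinate functionals composed with the projection. By \cite[Proposition 3.a.6]{LT} there is a constant $C$ such that
\[ \Big\|\sum_{k\in\Lambda}\pm e_k^*\Big\|\,\Big\|\sum_{k\in\Lambda}\pm e_k\Big\|\le C|\Lambda| \]
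for all finite $\Lambda$ and all choices of signs. Partition $\N$ into sets $\Lambda_p$ of size $p^2+p+1$. Let $S_i\in\B(E)$ be the projection followed by the signed permutation of the basis which acts as $h_{p,i}$ on each $\Lambda_p$.

Let $d$ be a sum of $r$ elementary tensors with $\pi(d)=I$. Choose $p$ with $n=|\Lambda_p|\ge2r$, and let $\mathcal A$ be adequate for $d$, the tensors $S_i\cdot d$, $d\cdot S_i$, and their differences. Using \eqref{e:rep}, define a linear map from $\mathcal A\otimes\mathcal A$ to matrix-valued functions by
\[ \Theta(a\otimes b)=\big[(a^*e_k^*)(be_l)\big]_{k,l\in\Lambda_p}, \]
where each entry is a pointwise product of two functions. Every value of $\Theta(a\otimes b)$ has rank at most one. Hence Khintchine's inequality, with independent random signs $\epsilon_k,\epsilon_l'$, gives
\begin{equation}\label{e:kh}
\begin{split}
\int\norm{\Theta(a\otimes b)}_{S_1}d\mu
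&=\int\Big(\sum_k|a^*e_k^*|^2\Big)^{1/2}\Big(\sum_l|be_l|^2\Big)^{1/2}d\mu\\
&\le3\,\mathbb E\int\Big|a^*\sum_k\epsilon_ke_k^*\Big|\,\Big|b\sum_l\epsilon'_le_l\Big|\,d\mu
\le3Cn\norm a\norm b.
\end{split}
\end{equation}
The values of $X=\Theta(d)$ have rank at most $r$, and $\int\operatorname{tr}X\,d\mu=\sum_{k\in\Lambda_p}e_k^*(\pi(d)e_k)=n$. Also $\Theta(S_i\cdot d-d\cdot S_i)=h_{p,i}X-Xh_{p,i}$. Applying Lemma~\ref{l:oza} pointwise, we get
\[ \kappa n\le\kappa\int\norm X_{S_1}d\mu\le6Cn\sum_{i=1}^3\norm{S_i\cdot d-d\cdot S_i}. \qedhere \]
\end{proof}

\begin{rem}
Apart from \eqref{e:kh}, this proof follows \cite{Oza}. For $E=\ell_p$, \eqref{e:kh} is the estimate which is said in \cite[Remark 2.2]{Oza}, without proof, to fail for general $p$. The calculation above shows that it does hold up to a constant. A related estimate for operators into $\ell_2^n$ is used in \cite{Run}.
\end{rem}

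A lattice may contain $c_0$ without containing a complemented copy, and this case needs a different argument. Recall that $(y_n)$ is \emph{weakly summable} if $e_n\mapsto y_n$ extends to an operator $c_0\to E$.

\begin{lem}\label{l:mod}
Suppose that $E$ has no complemented copy of $c_0$. If $(y_n)$ is weakly summable in $E$ and $(\psi_n)$ is weak$^*$-null in $E^*$, then $\pair{|\psi_n|}{|y_n|}\to0$.
\end{lem}

\begin{proof}
First, $\psi_n(z_n)\to0$ for every weakly summable $(z_n)$. Otherwise the composite $c_0\to E\to c_0$ defined by $(z_n)$ and $(\psi_n)$ is not compact. It is then an isomorphism on some copy of $c_0$, whose image is complemented by Sobczyk's theorem. So the identity of $c_0$ factors through $E$, contrary to hypothesis.

Put $s_0=0$ and $s_n=(\sum_{k\le n}|y_k|^2)^{1/2}$. By Khintchine's inequality, $\sup_n\norm{s_n}<\infty$. Fix $\eta>0$ and put $v_n=(|y_n|-\eta s_{n-1})_+$. For real numbers $y>\eta s\ge0$ we have
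\[ \sqrt{s^2+y^2}-s\ge\frac{y^2}{y+2s}\ge\frac y{1+2/\eta}. \]
Hence $v_n\le(1+2/\eta)(s_n-s_{n-1})$, and the partial sums of $\sum v_n$ are bounded in norm. So every sequence with $|z_n|\le v_n$ is weakly summable, and the first paragraph gives $\pair{|\psi_n|}{v_n}\to0$. Since $|y_n|\le v_n+\eta s_{n-1}$ and $\eta$ is arbitrary, the result follows.
\end{proof}

\begin{prop}\label{p:c0}
If $E$ contains $c_0$ but has no complemented copy of $c_0$, then some single operator is an obstruction.
\end{prop}

\begin{proof}
Let $J:c_0\to E$ be an embedding. The Josefson--Nissenzweig theorem provides a normalized weak$^*$-null sequence $(\phi_k)$ in $E^*$. It defines a non-compact operator $R:E\to c_0$. Put $T=JR$.

Take a bounded sequence whose image under $R$ is separated and converges coordinatewise, and form normalized differences. This gives a bounded sequence $(x_n)$ such that $\norm{Rx_n}=1$ and $Rx_n\to0$ coordinatewise. Passing to a subsequence and multiplying by unimodular scalars, we may assume that $(Rx_n)$ is weakly summable and that $\phi_{k_n}(x_n)=1$ for some $k_n\to\infty$. Choose a bounded sequence $(\chi_n)$ in $E^*$ such that $J^*\chi_n$ is the $k_n$th coordinate functional. Then $(Tx_n)$ is weakly summable, $T^*\chi_n=\phi_{k_n}$ is weak$^*$-null, and $\chi_n(Tx_n)=1$.

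Let $d=\sum_{i=1}^ra_i\otimes b_i$ with $\pi(d)=I$, and let $\mathcal A$ be adequate for $T\cdot d$, $d\cdot T$ and their difference. For each $n$, use \eqref{e:rep} to define $\Theta_n(a\otimes b)$ as the pointwise product $(a^*\chi_n)(bx_n)\in L_1(\mu_n)$. The functions $u_n=\Theta_n(T\cdot d)$ and $v_n=\Theta_n(d\cdot T)$ both have integral $1$. With $C=\sup_n\norm{\chi_n}\norm{x_n}$, it follows that
\[ 2C\norm{T\cdot d-d\cdot T}\ge\norm{u_n-v_n}_1\ge2-2\int|u_nv_n|^{1/2}d\mu_n. \]
By Cauchy--Schwarz,
\[ \int|u_nv_n|^{1/2}d\mu_n\le\sum_{i,k=1}^r\pair{|a_i^*T^*\chi_n|}{|b_kTx_n|}^{1/2}\pair{|a_k^*\chi_n|}{|b_ix_n|}^{1/2}. \]
In each term the first factor tends to zero by Lemma~\ref{l:mod}, and the second is bounded. Thus $\norm{T\cdot d-d\cdot T}\ge1/C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
If $E$ is not reflexive, then $E$ or $E^*$ contains $c_0$ \cite[\S2.4]{MN}. In the latter case $E$ has a complemented copy of $\ell_1$ \cite[Proposition 2.e.8]{LT}. So under either hypothesis of the theorem, one of Propositions~\ref{p:sym} and~\ref{p:c0} applies. Now use Lemma~\ref{l:obs}.
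\end{proof}

\section{A Banach lattice with few operators}

\subsection{The construction}

Call a lattice norm on $\C^M$ \emph{cyclic} if the cyclic shift is an isometry. Partition $\N$ into finite intervals $I_1<I_2<\cdots$ and give each $\C^{I_n}$ a cyclic lattice norm $G_n$. By compactness in each dimension, we can arrange that every cyclic lattice norm on every $\C^M$ is within a factor $2$ of infinitely many $G_n$ with $|I_n|=M$. This choice matters only in Proposition~\ref{p:K}. For $x,f\in c_{00}$ put
\[ \rho(x)=(\norm{P_{I_n}x}_{G_n})_n,\qquad\rho^*(f)=(\norm{P_{I_n}f}_{G_n}^*)_n,\qquad\norm x_Z=\norm{\rho(x)}_2. \]
Then $\norm f_Z^*=\norm{\rho^*(f)}_2$ and $|\pair fx|\le\pair{\rho^*(f)}{\rho(x)}$. Write $A\prec A'$ if $A<A'$ and no $I_n$ meets both sets.

Put $\theta_0=2/3$ and $\theta_j=4^{-j}$ for $j\ge1$. Thus $\sum_{j\ge0}\theta_j=1$, and $\sum_{i>j}\theta_i=\theta_j/3$ for $j\ge1$. Choose integers $9\le N_1<N_2<\cdots$ with
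\begin{equation}\label{e:growth}
N_{j-1}N_j^{-\theta_j/6}\to0.
\end{equation}
Consider the countably many tuples $(j;A_1,\dots,A_l)$ with $j\ge1$, $0\le l<N_j$ and $A_1\prec\dots\prec A_l$. Choose an injection $\sigma$ from these tuples to $\N$ such that $t=\sigma(j;A_1,\dots,A_l)$ satisfies $\eps_t\le N_j^{-2}$, and also $t\ge\max A_l$ if $l\ge1$.

A \emph{$j$-special functional} is a sum $g=g_1+\dots+g_{N_j}$ for which there are sets $A_1\prec\dots\prec A_{N_j}$ with
\[ g_l\ge0,\qquad\supp g_l\subseteq A_l,\qquad\rho^*(g_l)\in B_{t_l},\quad\text{where }t_l=\sigma(j;A_1,\dots,A_{l-1}). \]
We call $t_l$ the \emph{type} of the summand $g_l$. The restriction of $g$ to any set is again $j$-special. Define lattice norms by $\norm x_{(0)}=\norm x_2$ and
\[ \norm x_{(j)}=\max\Big\{\norm x_Z,\ \sup_{g\ j\text{-special}}\pair g{|x|}\Big\}\qquad(j\ge1). \]
For $j\ge1$ we have
\begin{equation}\label{e:equiv}
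\norm x_Z\le\norm x_{(j)}\le\sqrt{N_j}\,\norm x_Z,\qquad\norm f_{(j)}^*\le\norm f_Z^*\le\sqrt{N_j}\,\norm f_{(j)}^*.
\end{equation}

An \emph{array} is a uniformly bounded sequence $\bx=(x^j)_{j\ge0}$ of non-negative vectors supported in a common finite set; the superscript $j$ is an index. Arrays are added and ordered componentwise. Put
\[ \Pi\bx=\prod_{j\ge0}(x^j)^{\theta_j},\qquad c(\bx)=\prod_{j\ge0}\max\{1,\norm{x^j}_{(j)}\}^{\theta_j}, \]
and define $c^*$ in the same way from the dual norms. The map $\Pi$ is monotone, positively homogeneous, and additive on disjointly supported arrays. Let $\X$ be the completion of $c_{00}$ for
\[ \norm x=\inf\{\lambda>0:|x|\le\lambda\Pi\bx\text{ for some array with }c(\bx)=1\}. \]
H\"older's inequality shows that this is a lattice norm. It also shows that, for any bounded sequence of numbers $\lambda_j\ge1$,
\begin{equation}\label{e:holder}
\begin{aligned}
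\norm{x^j}_{(j)}\le\lambda_j\text{ for all }j\quad&\Longrightarrow\quad\norm{\Pi\bx}\le\textstyle\prod_j\lambda_j^{\theta_j},\\
\norm{f^j}^*_{(j)}\le\lambda_j\text{ for all }j\quad&\Longrightarrow\quad\norm{\Pi\ff}^*\le\textstyle\prod_j\lambda_j^{\theta_j}.
\end{aligned}
\end{equation}

Define $Y$ in the same way as $\X$, using only $j\ge1$ and the exponents $3\theta_j$. The norm of $\X$ is that of the Calder\'on product $\ell_2^{2/3}Y^{1/3}$, which on $c_{00}$ is the norm of the complex interpolation space $[\ell_2,Y]_{1/3}$ \cite{Cal}. A complex interpolation space is uniformly convex if one endpoint is \cite{CR}. Hence $\X$ is uniformly convex, and so reflexive.

\subsection{Norming functionals and averages}

\begin{lem}\label{l:norming}
If $y\in c_{00}$ is non-negative and $\norm y=1$, there is an array $\ff$ supported in $\supp y$ with $c^*(\ff)=1$ and $\pair{\Pi\ff}y\ge1$.
\end{lem}

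\begin{proof}
Let $g\ge0$ be a norm-one functional with $\pair gy=1$, and put $u=gy$. By Lemma~\ref{l:loz}, $u=w^jf^j$, where both factors have the same support as $u$ and $\norm{w^j}_{(j)},\norm{f^j}_{(j)}^*\le1$. Put $w=\prod_j(w^j)^{\theta_j}$. Then $\norm w\le1$ and $w\,\Pi\ff=u$. Summing over $\supp u$,
\[ 1=\Big(\sum u\Big)^2\le\Big(\sum\frac{uy}w\Big)\Big(\sum\frac{uw}y\Big)=\pair{\Pi\ff}y\pair gw\le\pair{\Pi\ff}y.\qedhere \]
\end{proof}

Call a sequence of arrays $(\ff_k)$ \emph{tame} if $c^*(\ff_k)=1$ for all $k$ and, for each $j\ge1$, we have $\norm{f_k^j}_Z^*\le1$ for all large $k$. Special functionals with different indices $j$ are nearly disjoint, and this lets us choose norming arrays to be tame.

\begin{lem}\label{l:tame}
Let $y_1\prec y_2\prec\cdots$ be non-negative with $\norm{y_k}=1$. After passing to a subsequence, there is a tame sequence $(\ff_k)$, with $\ff_k$ supported in $\supp y_k$, such that $\inf_k\pair{\Pi\ff_k}{y_k}>0$.
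\end{lem}

\begin{proof}
Start with the arrays $\ff_k$ from Lemma~\ref{l:norming}, and let $j\ge1$. By the Hahn--Banach theorem, $f_k^j$ is a limit of convex combinations of $j$-special functionals and elements of the unit ball of $Z^*$, all restricted to $\supp y_k$. In a $j$-special functional, the first summand whose set $A_l$ meets $\supp y_k$ has $Z^*$-norm at most $1$. Every later summand has type at least $\min\supp y_k\ge k$. Hence $\norm{f_k^j-g_k^j}_Z^*\le2$ for some non-negative combination $g_k^j$ of summands of $j$-special functionals, in which all types are at least $k$ and the coefficients sum to at most $N_j$.

Put $b_k^j=\rho^*(g_k^j)$. Since $\rho^*$ is sublinear and $\sigma$ is injective, Lemma~\ref{l:OS}(a) gives
\[ \pair{b_k^i}{b_k^j}\le N_iN_j\eps_k\qquad(i\ne j). \]
For large $k$, choose $J_k\to\infty$ with $J_kN_{J_k}^2\eps_k\le1$. Partition $\N$ into sets $W_k^1,\dots,W_k^{J_k}$ by assigning each $I_n$ to an index $j\le J_k$ which maximizes $b_k^j(n)$. For $j\le J_k$, the squared $Z^*$-norm of the part of $g_k^j$ outside $W_k^j$ is at most $\sum_{i\le J_k,\,i\ne j}\pair{b_k^i}{b_k^j}\le1$. Therefore
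\begin{equation}\label{e:off}
\norm{P_{\N\setminus W_k^j}f_k^j}_Z^*\le3\qquad(1\le j\le J_k).
\end{equation}

Put $m_k^j=\pair{\Pi\ff_k}{P_{W_k^j}y_k}$. If $m_k^i\not\to0$ as $k\to\infty$ for some $i$, pass to a subsequence on which it is bounded away from zero, and put $V_k=W_k^i$ and $C=\sqrt{N_i}\ge3$. Otherwise, choose $J_k'\le J_k$ tending to infinity so slowly that $\sum_{j\le J_k'}m_k^j\le1/2$, and put $V_k=\N\setminus\bigcup_{j\le J_k'}W_k^j$ and $C=3$. In both cases \eqref{e:equiv} and \eqref{e:off} show that the arrays $(C^{-1}P_{V_k}f_k^j)_{j\ge0}$ have the required properties.
\end{proof}

For vectors, the corresponding control comes from the coding.

\begin{lem}\label{l:ramsey}
Let $j,L\ge1$ and $D_1\prec D_2\prec\cdots$. Let $v_k\ge0$ be supported in $D_k$, with $\norm{v_k}_{(j)}\le1$. Then there is an infinite $M\subseteq\N$ such that $\norm{v[F]}_{(j)}\le3$ whenever $F\subseteq M$ and $1\le|F|\le L$.
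\end{lem}

\begin{proof}
Put $\delta=1/(LN_j)$. Let $T_k$ be the set of $t$ such that $\pair{b_t}{\rho(v_k)}>\delta$ for some $b_t\in B_t$. If $m$ members of $T_k$ satisfy $\eps_t\le\delta^2/2$, then summing over them gives
\[ m^2\delta^2\le\Big\|\sum b_t\Big\|_2^2\le m+m^2\delta^2/2, \]
so $m\le2/\delta^2$. Thus $\sup_k|T_k|<\infty$. Let $Q_k$ consist of the numbers $\max A_i$, for all sets $A_i$ occurring in tuples with $\sigma(j;A_1,\dots,A_l)\in T_k$. Then $\sup_k|Q_k|<\infty$ as well.

Colour each triple $k<k'<k''$ according to whether $Q_{k''}$ meets the interval $[\min D_k,\max D_{k'}]$, and let $M$ be an infinite homogeneous set given by Ramsey's theorem. The sets $Q_{k''}$ cannot meet arbitrarily many disjoint intervals, so for triples from $M$ the intersection is always empty.

Let $F\subseteq M$ with $1\le|F|\le L$, and let $g=\sum g_l$ be $j$-special with sets $A_l$. Since $\norm{v[F]}_Z\le1$, it suffices to prove that
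\[ \sum_{k\in F}\pair g{v_k}\le2+\sqrt{|F|}. \]
Let $k''$ be the last element of $F$ such that $\pair{g_l}{v_{k''}}>\delta$ for some $l$, and fix such an $l$. (If there is none, the sum is at most $LN_j\delta=1$.) The indices after $k''$ contribute at most $1$ in total, and so does $k''$ itself. We are therefore done unless at least two elements of $F$ precede $k''$.

Let $k<k'$ be the first and last of these, and put $U=[\min D_k,\max D_{k'}]$. For $i<l$ we have $\max A_i\in Q_{k''}$, while for $i\ge l$ we have $\max A_i\ge\min D_{k''}$. So no $\max A_i$ lies in $U$, and hence at most one $A_i$ meets $U$. Since $\norm{g_i}_Z^*\le1$, the indices before $k''$ contribute at most $\sqrt{|F|}$.
\end{proof}

A \emph{system} consists of sets $D_1\prec D_2\prec\cdots$ and arrays $\bx_k,\ff_k$ supported in $D_k$, where $c(\bx_k)=1$ and $(\ff_k)$ is tame. Any subsequence of a system is a system.

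\begin{cor}\label{c:avg}
Given a system and $L\ge1$, there is an infinite $M\subseteq\N$ such that $c(\bx[F])\le6$ and $c^*(\ff[F])\le2$ whenever $F\subseteq M$ and $1\le|F|\le L$.
\end{cor}

\begin{proof}
Choose $J$ with $\prod_{j>J}L^{\theta_j/2}\le2$. The components with $j=0$ have norm at most $1$, and those with $j>J$ have norm at most $\sqrt L$. For $1\le j\le J$, successive applications of Lemma~\ref{l:ramsey} give $\norm{x^j[F]}_{(j)}\le3$. For the same $j$, tameness gives $\norm{f^j[F]}_{(j)}^*\le\norm{f^j[F]}_Z^*\le1$ once $\min M$ is large.
\end{proof}

The constants in the next lemma do not depend on $j$ or $t$, and this is essential.

\begin{lem}\label{l:typed}
Given a system and $j,t,m\ge1$, there are a non-negative $a\in c_{00}$ supported in $[m,\infty)$ with $\norm a_2=1$, and arrays $\bz\le\sum_ka(k)\bx_k$ and $\bh\le\sum_ka(k)\ff_k$, such that $c(\bz)=c^*(\bh)=1$ and
\[ \sum_ka(k)\Pi\bx_k\le36\,\Pi\bz,\qquad\sum_ka(k)\Pi\ff_k\le4\,\Pi\bh,\qquad\tfrac12\rho(z^j),\ \tfrac12\rho^*(h^j)\in B_t. \]
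\end{lem}

\begin{proof}
To \emph{normalize} an array $\bx$, divide each $x^i$ by $\max\{1,\norm{x^i}_{(i)}\}$. This divides $\Pi\bx$ by $c(\bx)$. Arrays of functionals are normalized using the dual norms.

Discard finitely many terms, so that $k\ge m$ and $\norm{f_k^j}_Z^*\le1$ throughout. Choose non-negative unit vectors $w_k\in\ell_2$, supported in $\{n:I_n\cap D_k\ne\emptyset\}$, with $\rho(x_k^j)+\rho^*(f_k^j)\le2w_k$. Choose $H_1<H_2<\cdots$ with $|H_r|=L_r$, such that every non-empty subset of each $H_r$ satisfies the bounds of Corollary~\ref{c:avg}. Let $F_r$, $w_r'$ and $R$ be given by Lemma~\ref{l:OS}(b).

The normalizations $\bx_r'$ and $\ff_r'$ of $\bx[F_r]$ and $\ff[F_r]$ again form a system; tameness persists because $Z^*$ is an $\ell_2$-sum. Applying Corollary~\ref{c:avg} to its subsequence indexed by $R$, we find $F\subseteq R$ with $|F|=n_t$, $c(\bx'[F])\le6$ and $c^*(\ff'[F])\le2$. Let $\bz$ and $\bh$ be the normalizations of $\bx'[F]$ and $\ff'[F]$, and put
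\[ a=n_t^{-1/2}\sum_{r\in F}|F_r|^{-1/2}1_{F_r}. \]
The two normalizations account for the constants $36$ and $4$. Finally, $\frac12\rho(z^j)$ and $\frac12\rho^*(h^j)$ are dominated by $\sum_ka(k)w_k=w'[F]\in B_t$.
\end{proof}

\subsection{The operators on $\X$}

\begin{prop}\label{p:diag}
Every $T\in\B(\X)$ is the sum of a diagonal operator and a compact operator.
\end{prop}

\begin{proof}
The diagonal of $T$ is bounded, by unconditionality, so we may assume that it is zero. Suppose that $T$ is not compact, and put $\delta=\frac18\operatorname{dist}(T,\K(\X))$.

We first separate supports, as in \cite[\S5.1]{GM2}. Compressing $T$ to a tail of the basis changes it by a finite-rank operator. So there are sets $D_1\prec D_2\prec\cdots$ with $\norm{P_{D_k}TP_{D_k}}>4\delta$. As the diagonal is zero, $P_DTP_D$ is four times the average of $P_{D\setminus A}TP_A$ over $A\subseteq D$. Hence there are partitions $D_k=D_k'\sqcup D_k''$ and vectors $\xi_k$ supported in $D_k'$, with $\norm{\xi_k}<1$ and $\norm{P_{D_k''}T\xi_k}>\delta$.

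Choose arrays $\bx_k$ supported in $D_k'$ with $c(\bx_k)=1$ and $|\xi_k|\le\Pi\bx_k$. After passing to a subsequence, Lemma~\ref{l:tame} gives $\gamma>0$ and a tame sequence $(\ff_k)$, with $\ff_k$ supported in $D_k''$, such that $\pair{\Pi\ff_k}{|T\xi_k|}\ge\gamma$. Take $\psi_k$ with $|\psi_k|=\Pi\ff_k$ and $\pair{\psi_k}{T\xi_k}\ge\gamma$. For non-negative $a\in c_{00}$, averaging $\pair{\sum\epsilon_ka(k)\psi_k}{T\sum\epsilon_ka(k)\xi_k}$ over signs yields
\begin{equation}\label{e:lower}
\gamma\norm a_2^2\le\norm T\,\Big\|\sum_ka(k)\Pi\bx_k\Big\|\,\Big\|\sum_ka(k)\Pi\ff_k\Big\|^*.
\end{equation}

Fix $j\ge2$ and put $N=N_j$. Apply Lemma~\ref{l:typed} recursively to get $a_1<\dots<a_N$ and arrays $\bz_l,\bh_l$. At step $l$ we use
\[ t_l=\sigma(j;A_1,\dots,A_{l-1}),\qquad\text{where }A_i=\bigcup_{k\in\supp a_i}D_k''. \]
Put $\bz=\sum_l\bz_l$ and $\bh=\sum_l\bh_l$. Taking $a=\sum_la_l$ in \eqref{e:lower} gives
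\begin{equation}\label{e:lower2}
\gamma N\le144\,\norm T\,\norm{\Pi\bz}\,\norm{\Pi\bh}^*.
\end{equation}
We claim the following upper bounds for the components.
\[
\begin{array}{c|cccc}
 & i=0 & 1\le i<j & i=j & i>j\\ \hline
\norm{z^i}_{(i)}\rule{0pt}{14pt} & \sqrt N & \sqrt{N_iN} & \sqrt N & N\\[3pt]
\norm{h^i}^*_{(i)} & \sqrt N & \sqrt{N_iN} & 2 & N
\end{array}
\]
The first column follows from orthogonality, the second from \eqref{e:equiv}, and the last from the triangle inequality. By construction $\frac12h^j$ is $j$-special, so $\norm{h^j}_{(j)}^*\le2$.

It remains to bound $\norm{z^j}_{(j)}$. We have $\norm{z^j}_Z\le\sqrt N$. Let $g=\sum g_m$ be $j$-special, with sets $A_m'$ and types $t_m'$. If $t_m'\ne t_l$, then $\pair{g_m}{z_l^j}\le2N^{-2}$ by Lemma~\ref{l:OS}(a) and the choice of $\sigma$. So these pairs $(m,l)$ contribute at most $2$ to $\pair g{z^j}$. If $t_m'=t_l$, then $m=l$ and $A_i'=A_i$ for all $i<l$. Take the largest such $l$, if there is one. Then $g_1,\dots,g_{l-1}$ are supported in $\bigcup_kD_k''$, where $z^j$ vanishes. So the matching pairs contribute at most $\pair{g_l}{z_l^j}\le1$. Thus $\pair g{z^j}\le3\le\sqrt N$, which proves the claim.

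By \eqref{e:holder} and the identity $\sum_{i>j}\theta_i=\theta_j/3$,
\[ \norm{\Pi\bz}\,\norm{\Pi\bh}^*\le2N_{j-1}N^{1-\theta_j/2+\theta_j/3}. \]
So \eqref{e:lower2} gives $\gamma\le288\norm TN_{j-1}N_j^{-\theta_j/6}$ for every $j\ge2$, contradicting \eqref{e:growth}.
\end{proof}

Although $\X$ has few operators, its finite-dimensional pieces have many symmetries. The next proof verifies Property $(\mathbb A)$ of Gr{\o}nb{\ae}k, Johnson and Willis and uses their averaging argument \cite{GJW}.

\begin{prop}\label{p:K}
$\K(\X)$ is amenable.
\end{prop}

\begin{proof}
Fix $m$, put $M=2^{m+2}$, and index $\C^M$ by $\mathbb Z/M\mathbb Z$. Define a cyclic lattice norm by
\[ \norm x_G=\max_\tau\Big\|\sum_{i=1}^mx(\tau+2^i)e_i\Big\|_Y. \]
The set $\Sigma=\{2,4,\dots,2^m\}$ meets each of its non-trivial translates in at most one point. Hence the unit vectors of $G$ indexed by $\Sigma$ are isometrically equivalent to $e_1,\dots,e_m$ in $Y$. Choose $n$ with $\min I_n>m$ and $G_n$ within a factor $2$ of $G$, and regard $\Sigma$ as a subset of $I_n$.

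At most one summand of a special functional meets $I_n$. So on $\C^{I_n}$ all the norms $\norm\cdot_{(j)}$ with $j\ge1$ equal $G_n$, and by the arithmetic--geometric mean inequality the norm of $Y$ does too. This has two consequences for $\X=\ell_2^{2/3}Y^{1/3}$. First, the involution $U$ which swaps $\{1,\dots,m\}$ with $\Sigma$ and fixes the other coordinates has norm at most $2+2+1=5$. Second, the finite group $\Gamma$ generated by the cyclic shift and the sign changes of $\C^{I_n}$ acts isometrically on this subspace of $\X$.

Extend the elements of $\Gamma$ by zero on the other coordinates, and put
\[ d_m=\frac1{|\Gamma|}\sum_{g\in\Gamma}UgU\otimes Ug^{-1}U. \]
Then $\norm{d_m}\le5^4$, and $\pi(d_m)$ is the projection onto a set of coordinates containing $\{1,\dots,m\}$. The tensor $d_m$ commutes with $U\Gamma U$. Since $\Gamma$ spans $\B(\C^{I_n})$, it commutes with $P_{[1,m]}TP_{[1,m]}$ for every $T$. The basis is shrinking because $\X$ is reflexive, so these compressions converge in norm to $T$ when $T$ is compact. Hence $(d_m)$ is a bounded approximate diagonal for $\K(\X)$.
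\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
Part (i) is Proposition~\ref{p:diag}. It shows that $\B(\X)/\K(\X)\cong\ell_\infty/c_0$, which is amenable. Together with Proposition~\ref{p:K}, this proves (ii).
\end{proof}

\section{Related examples and variations}

\begin{eg}
For $E=L_1$, Proposition~\ref{p:sym} gives an obstruction whose members factor through $\ell_1$ and are therefore representable. So we recover the full statement of \cite{Choi}, including the assertion about subalgebras. Theorem~\ref{t:A} also applies to every infinite-dimensional $L_p(\mu)$ with $1\le p\le\infty$, to every space with a symmetric basis, and to $C(K)$ for every infinite compact Hausdorff space $K$, metrizable or not.
\end{eg}

\begin{rem}\label{r:DN}
The algebra $\B(\X\oplus\X)\cong M_2(\B(\X))$ is amenable. This conflicts with \cite[Theorem 3.3]{DN}, which asserts non-amenability for the square of any infinite-dimensional reflexive space with the approximation property. That assertion is deduced from \cite[Corollary 2.6]{DN}: if $A$ is Arens regular and $A^{**}$ is amenable, then so is every closed subalgebra of $A^{**}$ containing $A$ as an ideal. The corollary fails for $A=c_0$. Indeed, let $(\lambda_n)$ be dense in the unit circle and let $A(\mathbb D)$ be the disc algebra. Then $c_0+\{(f(\lambda_n))_n:f\in A(\mathbb D)\}$ is a closed subalgebra of $\ell_\infty$ which has the non-amenable algebra $A(\mathbb D)$ as a quotient.
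\end{rem}

In the non-reflexive case of Theorem~\ref{t:A}, neither assumption can be omitted. The Argyros--Haydon space shows this for the lattice structure, and $\X$ shows it for non-reflexivity. We do not have a characterization of the reflexive lattices $E$ for which $\B(E)$ is amenable.

\appendix
\section{A direct proof of Lemma~\ref{l:OS}}\label{app}

The method is that of \cite{OS}, with a mixed Tsirelson norm in place of Schlumprecht's norm. Put $n_0=1$ and $n_t=2^t(3n_{t-1})^{t+1}$. The usual iteration, starting from $\norm\cdot_\infty$, gives a lattice norm on $c_{00}$ satisfying
\[ \tn\xi=\max\Big\{\norm\xi_\infty,\ \sup_{t\ge1}2^{-t}\tn\xi_{n_t}\Big\},\qquad\text{where }\tn\xi_n=\sup\sum_{i=1}^n\tn{P_{U_i}\xi}. \]
The last supremum is over disjoint intervals $U_1,\dots,U_n$. Below, $\Ent$ refers to this norm.

Call non-negative $\xi,\phi\in c_{00}$ a \emph{$t$-pair} if $\tn\xi_{n_{t-1}}\le3$ and $\pair\phi\eta\le2^{-t}\tn\eta_{n_t}$ for all $\eta\ge0$. Let $B_t$ consist of the non-negative $w\in c_{00}$ such that $\norm w_2\le1$ and $\norm{(w-\sqrt{\xi\phi})_+}_2\le2^{-t}$ for some $t$-pair $(\xi,\phi)$.

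\medskip\noindent\emph{Proof of (a).}
The first assertion is clear. If $(\xi,\phi)$ is an $s$-pair and $(\eta,\psi)$ is a $t$-pair with $s<t$, then
\[ \pair{\sqrt{\xi\phi}}{\sqrt{\eta\psi}}^2\le\pair\phi\eta\pair\psi\xi\le2^{-s}\tn\eta_{n_s}\tn\xi\le9\cdot2^{-s}. \]
So $\pair vw\le3\cdot2^{-s/2}+2^{-s}+2^{-t}\le\eps_s$ for $v\in B_s$ and $w\in B_t$.

\medskip\noindent\emph{Proof of (b): choosing $L_r$ and $F_r$.}
Fix $r$ and put $N=n_r$. Choose $\tau$ with $n_{\tau-1}\ge N^{4^r}$, and put $K=4^r\tau$ and $L_r=N^K$. Then $L_r\le n_\tau$.

Given $(w_k)$ and $H_r$, put $u_F=w[F]^2$ and $q(F)=\Ent(u_F)+\log|F|$ for non-empty $F\subseteq H_r$. Let $\zeta_F$ be a maximizer for $u_F$, as in Lemma~\ref{l:loz}. The norms $\lambda_k$ of the restrictions of $\zeta_{H_r}$ to the sets $\supp w_k$ satisfy $\sum_k\lambda_k\le2^\tau$. By concavity of the logarithm,
\[ q(H_r)\le\frac1{L_r}\sum_{k\in H_r}\big(q(\{k\})+\log\lambda_k\big)+\log L_r\le\frac1{L_r}\sum_{k\in H_r}q(\{k\})+\tau\log2. \]
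Split $H_r$ into $N$ consecutive equal parts, split each part likewise, and continue for $K$ levels. Telescoping the averages of $q$ over these levels, we find a set $F_r$ in this tree, with children $F^1,\dots,F^N$, such that
\[ \Delta:=q(F_r)-\frac1N\sum_iq(F^i)\le\frac{\tau\log2}K\le4^{-r}. \]
Put $u=u_{F_r}$, $\xi_r=N^{-1}\sum_i\zeta_{F^i}$ and $\phi_r=u/\zeta_{F_r}$. These have the same support as $w_r'$, and
\[ \tn{\xi_r}\le1,\qquad\tn{\xi_r}_{n_r}\le2,\qquad\tn{\phi_r}^*\le1. \]
The middle bound holds because two families of $N$ disjoint intervals have fewer than $2N$ intersecting pairs. The vector $p=\xi_r\phi_r$ has sum at most $1$, and $\Delta=\sum u\log(u/p)$. Using $1-x\le-\log x$, we obtain
\begin{equation}\label{e:hell}
\norm{w_r'-\sqrt{\xi_r\phi_r}}_2^2\le2\sum u\big(1-\sqrt{p/u}\big)\le\Delta\le4^{-r}.
\end{equation}

\medskip\noindent\emph{Proof of (b): choosing $R$.}
Fix $t$, and choose $R=\{r_1<r_2<\cdots\}$ with $r_1\ge t$ and $\sum_{i\le k}\norm{\xi_{r_i}}_1\le2^{r_{k+1}}$ for all $k$. For finite $F\subseteq R$ put $\xi_F=\sum_{r\in F}\xi_r$. Then
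\begin{equation}\label{e:large}
2^{-s}\tn{\xi_F}_{n_s}\le2^{1-t}|F|+2\qquad(s\ge t).
\end{equation}
Indeed, each $r\ge s$ in $F$ contributes at most $2^{1-s}$. The largest $r<s$ contributes at most $\tn{\xi_r}\le1$. The remaining vectors have total $\ell_1$-norm at most $2^s$, so they contribute at most $1$.

Put $m=3n_{t-1}$. We show by induction on $d=0,\dots,t$ that, for all finite $F\subseteq R$,
\begin{equation}\label{e:ind}
\tn{\xi_F}\le2^{1-d}|F|+m^d\quad\text{and}\quad\tn{\xi_F}_{n_{t-1}}\le2^{1-d}|F|+m^{d+1}.
\end{equation}
The first inequality is trivial for $d=0$. For any $d$ it implies the second, because an interval cuts the supports of at most two $\xi_r$, and $n_{t-1}(m^d+2)\le m^{d+1}$. If $d<t$, the second inequality bounds $2^{-s}\tn{\xi_F}_{n_s}$ by $2^{-d}|F|+m^{d+1}$ for $1\le s<t$. The same bound holds for $s\ge t$ by \eqref{e:large}, and $\norm{\xi_F}_\infty\le1$. This gives the first inequality for $d+1$.

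Finally, let $|F|=n_t$. Taking $d=t$ in \eqref{e:ind} gives $\tn{\xi_F}_{n_{t-1}}\le3\cdot2^{-t}n_t$. Hence $\xi=2^tn_t^{-1}\xi_F$ and $\phi=2^{-t}\sum_{r\in F}\phi_r$ form a $t$-pair. By \eqref{e:hell} and disjointness of supports, $\norm{w'[F]-\sqrt{\xi\phi}}_2\le2^{-t}$. So $w'[F]\in B_t$. \hfill$\Box$

\end{document}
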